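\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Bin}{\operatorname{Bin}}

\begin{document}

\title{Complexity and Search: the query cost of a spin glass ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $K\ge3$, coming close to the ground state energy of the $K$-spin Ising glass is shown to require of order $N^K$ adaptive linear measurements of the couplings, however much computation is done between them. This is the size of the whole input, so the order is optimal. In the limit of large $K$ the best energy attainable with $N^{\theta K}$ measurements is determined exactly.
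\end{abstract}

\section{Introduction}

A central message of Sherrington's survey \cite{Sh} is that frustration and disorder produce landscapes in which local search sticks well above the lowest energy. The survey presents this as a picture, supported by replica theory. For the $K$-spin glass it is expressed as a separation between the states that exist and the states that a dynamics can reach.

Rigorous versions of the picture have mostly concerned algorithms that depend stably on the disorder, such as a bounded number of gradient steps. This paper proves a version that needs no stability and allows polynomially many steps. The only restriction is on the number of measurements made of the landscape, and the number allowed is the largest possible up to a constant factor.

We first state the main result and compare it with earlier work. We then give its consequences for dynamics and an exact solution at large $K$. The proofs are collected in Section~\ref{sec:meth}.

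\section{The Dean's Problem and $K$-spin Glasses}

In the Dean's Problem $N$ students must be divided between two dormitories, $\sigma_i=\pm1$, so as to respect their conflicting preferences. If each preference involves a group of $K$ students and is random, the cost is that of the $K$-spin glass,
\begin{equation}\label{eq:H}
H(\sigma)=-N^{-(K-1)/2}\sum_{i_1,\dots,i_K=1}^N J_{i_1\dots i_K}\,\sigma_{i_1}\cdots\sigma_{i_K},
\end{equation}
with independent standard Gaussian couplings.\footnote{One may instead keep only distinct indices, with one coupling for each set of $K$ sites, as in \cite{Sh}. The omitted terms have variance $O(1)$, so they are uniformly at most $\eta N$, for any fixed $\eta>0$, except with probability $e^{-\Omega(N^2)}$. Linear measurements of that model are linear measurements of $J$, so all our results carry over.} The case $K=2$ is the Sherrington--Kirkpatrick (SK) model.

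It is convenient to use the unit vectors $x=\sigma/\sqrt N$, which form a set $\Sigma_N$. All norms below are Euclidean unless marked otherwise. We call minus the energy per spin the \emph{depth},
\begin{equation}
e_J(x)=-H(\sigma)/N=N^{-1/2}\ip{J}{x^{\otimes K}},\qquad
\E\, e_J(x)e_J(x')=\ip{x}{x'}^K/N .
\end{equation}
The ground state depth
\begin{equation}\label{eq:eK}
e_K=\lim_{N\to\infty}\E\max_{x\in\Sigma_N}e_J(x)\le\sqrt{2\ln2}
\end{equation}
exists for every $K$, because the free energy converges at every temperature \cite{Pan}. Existence of this limit is the only input from spin glass theory that our proofs use.

Suppose now that the Dean is not shown the preferences but has to ask about them. A \emph{query} is a tensor $A\in(\R^N)^{\otimes K}$, and its answer is the exact number $\ip JA$. An \emph{algorithm} chooses each query as a measurable function of the earlier answers and of independent randomness, and finally outputs $\hat x\in\Sigma_N$. Computation and memory are unlimited. A single coupling, the energy of a configuration and the change in energy under a spin flip each cost one query. A gradient costs $N$ queries. With $N^K$ queries the Dean knows $J$ and can find the ground state.

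\begin{theorem}\label{thm:main}
For every $K\ge3$ there is $c=c(K)>0$ such that, for all large $N$, every algorithm making at most $cN^K$ queries satisfies
\[
\PP\big(e_J(\hat x)\ge e_K-c\big)\le e^{-cN}.
\]
\end{theorem}

Thus the query complexity of a near ground state is $\Theta(N^K)$.

The closest earlier results rest on the overlap gap property, proved for even $K\ge4$ in \cite{CGPR}. It obstructs message passing \cite{GJ} and low-degree polynomials \cite{GJW}. Huang and Sellke \cite{HS} found the exact limit of Lipschitz algorithms for even models, a class that includes the usual methods run for a bounded number of gradient evaluations. Their result identifies a sharp energy, which Theorem~\ref{thm:main} does not. Theorem~\ref{thm:main}, on the other hand, allows $cN^{K-1}$ gradient evaluations, used in any way, and includes odd $K$.

Exponential lower bounds on mixing times, such as \cite{KW}, concern the worst initial state and do not limit the energy reached from a typical one. Unconditional query lower bounds are known for the continuous random energy model \cite{ABM}, which has a built-in tree structure, and for planted matrix and tensor problems \cite{SER,TPCA}. We know of no earlier bound of order $N^K$ for the unplanted model \eqref{eq:H}.

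\section{Transfers and Extensions}

\subsection{Local dynamics and annealing}

Theorem~\ref{thm:main} turns the picture of a search that sticks into a statement about the usual dynamics.

\begin{corollary}
Let $K\ge3$ and $c=c(K)$. With probability $1-e^{-\Omega(N)}$, none of the following, started independently of $J$, visits a configuration of depth $e_K-c$ or more.
\begin{enumerate}
\item[(i)] Metropolis or Glauber dynamics, simulated annealing or parallel tempering, with any adaptive schedule, using at most $cN^K$ evaluations of energies or energy differences.
\item[(ii)] Any iteration with at most $cN^{K-1}$ steps, each based on the past and on one gradient or one complete set of local fields.
\item[(iii)] Any downhill single-flip rule that sees the local fields along its path and accepts only flips lowering $H$ by at least $8N^{2-K}/c$, run until it stops.
\end{enumerate}
The same is true of $e^{cN/2}$ independent runs on one sample $J$.
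\end{corollary}

\begin{proof}
In (i) and (ii) each of the polynomially many configurations visited is the output of an algorithm with at most $cN^K$ queries. Apply Theorem~\ref{thm:main} and a union bound, which also absorbs the repeated runs. For (iii), a Gaussian tail bound gives $\max_x|e_J(x)|\le2$ with probability at least $1-2e^{-N}$. On this event every run stops within $cN^{K-1}/2$ flips, and (ii) applies.
\end{proof}

At inverse temperature $\beta\ge(4\ln2)/c$, the Gibbs measure gives mass at most $2^{-N}$ to depths more than $c/2$ below the maximum, and the maximum concentrates around $e_K$. So no algorithm with $cN^K$ queries can equilibrate at such temperatures either.

\subsection{Large $K$ and the random energy model}

As $K\to\infty$ the ground state depth tends to $\sqrt{2\ln2}$, the value for Derrida's random energy model \cite{Der}, while stable algorithms attain a vanishing fraction of it \cite{GJK}. In this limit the whole trade-off between queries and energy can be found. Put $h(u)=-u\ln u-(1-u)\ln(1-u)$ and
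\begin{equation}
s(\theta)=h\Big(\frac{1-\sqrt{1-\theta}}2\Big),\qquad \mathcal E(\theta)=\sqrt{2s(\theta)} .
\end{equation}

\begin{theorem}\label{thm:large}
Fix $\theta,\eta\in(0,1)$. For every $K\ge K_0(\theta,\eta)$, the following hold with probability $1-e^{-\Omega(N)}$ as $N\to\infty$.
\begin{enumerate}
\item[(a)] Any given algorithm with at most $N^{\theta K}$ queries has $e_J(\hat x)\le\mathcal E(\theta)+\eta$.
\item[(b)] A certain non-adaptive algorithm with at most $N^{\theta K}$ queries has $e_J(\hat x)\ge\mathcal E(\theta)-\eta$.
\end{enumerate}
\end{theorem}

The curve $\mathcal E$ rises from $0$ to $\sqrt{2\ln2}$. Equivalently, depth $\sqrt{2h(u)}$, with $0<u<1/2$, costs $N^{(4u(1-u)+o_K(1))K}$ queries. Half the ground state depth, for example, costs about $N^{0.16K}$. To leading order, adaptivity gives no advantage.

\subsection{The SK model}

The restriction $K\ge3$ in Theorem~\ref{thm:main} is necessary. Incremental message passing \cite{Mon,EMS} comes within any fixed distance of $e_2$ using a bounded number of gradients, provided that the SK model has no overlap gap. That hypothesis has recently been verified \cite{Lop,Chen}. The query cost of a near ground state is therefore $O(N)$ for $K=2$ and $\Theta(N^K)$ for every $K\ge3$.

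\section{Methodologies}\label{sec:meth}

The idea of the proof of Theorem~\ref{thm:main} is to stop the algorithm when its queries first capture an appreciable part of $\hat x^{\otimes K}$. After conditioning on a small amount of information, the eventual output then has a mean of some length $r$ that is bounded away from zero. Being tied to a direction in this way costs depth of order $r^2$, because the susceptibility is finite. The depth gained up to that moment is at most of order $r^K$, and is also small because little has been captured. For $K\ge3$ the cost is the larger.

We use the following standard facts (see \cite{Ver,Tal}).
\begin{itemize}
\item The unit sphere of a $d$-dimensional space has a $\zeta$-net of at most $(1+2/\zeta)^d$ points. In particular it has a set of at most $3^d$ points such that every unit vector has inner product at least $1/2$ with one of them.
\item (Sudakov--Fernique.) If finite centred Gaussian processes satisfy $\E(X_a-X_b)^2\le\E(Y_a-Y_b)^2$ for all $a,b$, then $\E\max X\le\E\max Y$.
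\item The maximum of finitely many centred Gaussians of variance at most $1/N$ differs from its mean by more than $\zeta$ with probability at most $2e^{-N\zeta^2/2}$.
\item (Talagrand.) If $g$ has a law $\nu$ on $\R$ with a density, and $\tilde g$ is the non-decreasing function of $g$ with standard Gaussian law $\gamma$, then $\E(g-\tilde g)^2\le2\,\mathrm{KL}(\nu\|\gamma)$.
\end{itemize}
We write $\Pi_U$ for the orthogonal projection onto a subspace $U$.

\subsection{Adaptive coordinates}

For the impossibility statements we may fix the independent randomness, so that the algorithm is deterministic, with at most $Q$ queries. Append the query $\hat x^{\otimes K}$. Orthonormalize the queries as they are made, dropping dependent ones, and continue measurably to a basis $u_1,\dots,u_n$, where $n=N^K$. Put
\[
g_s=\ip J{u_s},\qquad \F_s=\sigma(g_1,\dots,g_s),\qquad U_s=\operatorname{span}(u_1,\dots,u_s),\qquad \Pi_s=\Pi_{U_s}.
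\]
Then $u_s$ and $U_s$ are $\F_{s-1}$-measurable. By induction, given $\F_s$ the tensor $(I-\Pi_s)J$ is standard Gaussian on $U_s^\perp$. Hence the $g_s$ are independent standard Gaussians and $J=\sum_sg_su_s$. For $\delta\in(0,1)$ define
\begin{equation}\label{eq:tau}
\tau=\min\{s:\ \|\Pi_s\hat x^{\otimes K}\|\ge\delta\}\in\{1,\dots,Q+1\}.
\end{equation}
This is not a stopping time, and we shall condition on its value. The first lemma, a form of Talagrand's transport argument \cite{Tal}, removes the bias that conditioning creates in the disorder.

\begin{lemma}\label{lem:transport}
Let $A\in\F_n$ have positive probability, write $\E_A$ for expectation conditional on $A$, and fix $0\le t<n$. There is a tensor $\tilde J$, standard Gaussian conditionally on $A$, such that $D=\Pi_t(J-\tilde J)$ is $\F_t$-measurable and, with $D'=J-\tilde J-D$,
\[
\E_A\|D\|^2\le2\ln\frac1{\PP(A)},\qquad
\E_A\|D'\|^2\le2\,\E_A\ln\frac1{\PP(A\mid\F_t)} .
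\]
\end{lemma}

\begin{proof}
Work conditionally on $A$. Let $\nu_s$ be the law of $g_s$ given $\F_{s-1}$, and let $\tilde g_s$ be the monotone image of $g_s$ with law $\gamma$. Then $\tilde g_s$ is $\F_s$-measurable and independent of $\F_{s-1}$. Put $\tilde J=\sum_s\tilde g_su_s$. For a fixed tensor $W$, successive conditioning gives
\[
\E_A\prod_s\exp\Big(i\tilde g_s\ip{u_s}W+\tfrac12\ip{u_s}W^2\Big)=1 .
\]
Since $\sum_s\ip{u_s}W^2=\|W\|^2$, the tensor $\tilde J$ is standard Gaussian.

Talagrand's inequality gives $\E_A(g_s-\tilde g_s)^2\le2\E_A\mathrm{KL}(\nu_s\|\gamma)$. We sum using the chain rule for relative entropy. The law of $(g_1,\dots,g_t)$ has density at most $1/\PP(A)$ with respect to $\gamma^{\otimes t}$, which gives the first bound. Given $\F_t$, the law of the remaining coordinates has density $\mathbf 1_A/\PP(A\mid\F_t)$, which gives the second.
\end{proof}

\subsection{What a set of queries can capture}

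The next lemma is deterministic and is the source of the exponent $K$. Its proof uses random sparsification in the manner of Maurey. It is essential that the correlation $a$ does not depend on $\rho$.

\begin{lemma}\label{lem:cover}
For $d\ge1$ and $\delta\in(0,1]$ there is $a=a(d,\delta)>0$ with the following property. For every $\rho>0$ there is $\varepsilon>0$ such that, for large $N$, each subspace $U\subset(\R^N)^{\otimes d}$ with $\dim U\le\varepsilon N^d$ admits a set $\mathcal C$ of at most $e^{\rho N}$ unit vectors in $\R^N$ for which
\[
\|y\|\le1,\quad\|\Pi_Uy^{\otimes d}\|\ge\delta\quad\Longrightarrow\quad\ip wy\ge a\ \text{ for some }w\in\mathcal C.
\]
\end{lemma}

\begin{proof}
For $d=1$ take a $1$-net of the unit sphere of $U$, and $a=\delta/2$. Let $d\ge2$ and argue by induction.

Write $u[z]\in(\R^N)^{\otimes(d-1)}$ for the contraction of the last index of $u$ with $z\in\R^N$, so that $\|u[z]\|\le\|u\|\|z\|$. For an orthonormal basis $(f_k)$ of $U$, define a positive semidefinite matrix $M$ by $\ip z{Mz}=\sum_k\|f_k[z]\|^2$. Its trace is $\dim U$. Hence the span $V$ of its eigenvectors with eigenvalue above $\sqrt\varepsilon N^{d-1}$ has dimension at most $\sqrt\varepsilon N$.

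For $p\in(0,1)$ let
\[
\mathcal Z=\big\{z\in(p\sqrt N)^{-1}\mathbb Z^N:\ \|z\|_1\le2\sqrt N,\ \|z\|\le2/p\big\}.
\]
Counting integer vectors of $\ell^1$ norm at most $2pN$ gives $|\mathcal Z|\le2^{2pN}\binom{N+\lfloor2pN\rfloor}{N}$. Fix $p=p(\rho)$ so small that this is at most $e^{\rho N/3}$.

For $z\in\mathcal Z$ consider the linear map $L_z:u\mapsto u[\Pi_{V^\perp}z]$ on $U$. Its squared Hilbert--Schmidt norm is
\[
\ip{\Pi_{V^\perp}z}{M\Pi_{V^\perp}z}\le4p^{-2}\sqrt\varepsilon N^{d-1}.
\]
Let $W_z\subset(\R^N)^{\otimes(d-1)}$ be spanned by its left singular vectors with singular value above $\delta^2/4$. Then
\begin{equation}\label{eq:dimW}
\dim W_z\le64\,p^{-2}\delta^{-4}\sqrt\varepsilon\,N^{d-1}.
\end{equation}

Take $y$ as in the statement. We claim that either $\|\Pi_Vy\|\ge\delta^2/4$, or $\|\Pi_{W_z}y^{\otimes(d-1)}\|\ge\delta^2/4$ for some $z\in\mathcal Z$. Suppose that the first alternative fails, and put $\omega=\Pi_Uy^{\otimes d}$, so that $\delta\le\|\omega\|\le1$.

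Round the coordinates of $y$ independently and without bias to neighbouring points of $(p\sqrt N)^{-1}\mathbb Z$, obtaining $z$. Then $\|z\|\le2/p$ and $\E\|z\|_1=\|y\|_1\le\sqrt N$, so $z\in\mathcal Z$ with probability at least $1/2$. Each coordinate has variance at most $1/(4p^2N)$. The map $z\mapsto\omega[\Pi_{V^\perp}z]$ has Hilbert--Schmidt norm at most $1$, so
\[
\E\big\|\omega[\Pi_{V^\perp}(y-z)]\big\|^2\le\frac1{4p^2N}.
\]
For large $N$ we can therefore fix $z\in\mathcal Z$ for which this norm is at most $\delta^2/4$. In the decomposition
\[
\omega[y]=\omega[\Pi_Vy]+\omega[\Pi_{V^\perp}(y-z)]+L_z\omega,
\]
the first two terms have norm at most $\delta^2/4$ and the third is within $\delta^2/4$ of $W_z$. As $\|\omega[y]\|\le1$, it follows that
\[
\delta^2\le\|\omega\|^2=\ip{\omega[y]}{y^{\otimes(d-1)}}\le\|\Pi_{W_z}y^{\otimes(d-1)}\|+3\delta^2/4 .
\]
This proves the claim.

Now apply the case $d=1$ to $V$, and the case $d-1$ to each $W_z$, with $\delta^2/4$ and $\rho/3$ in place of $\delta$ and $\rho$. By \eqref{eq:dimW} this is permitted when $\varepsilon$ is small. The union of the resulting sets has at most $e^{\rho N}$ elements, and we may take $a(d,\delta)=\min\{\delta^2/8,\ a(d-1,\delta^2/4)\}$.
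\end{proof}

We combine this with the pinning argument of Montanari \cite{Mon08} and of Raghavendra and Tan \cite{RT}, which makes a measure behave like a single pure state.

\begin{lemma}\label{lem:pure}
Let $a=a(K,\delta)$. For $\rho,\eta>0$ there is $\varepsilon>0$ such that the following holds for large $N$. Suppose that $\dim U\le\varepsilon N^K$ and that $\mu$ is a probability measure on $\{x\in\Sigma_N:\|\Pi_Ux^{\otimes K}\|\ge\delta\}$. Then there is a set $C$ with $\mu(C)\ge e^{-\rho N}$ such that the means $m$ of $x$ and $T$ of $x^{\otimes K}$ under $\mu(\cdot\mid C)$ satisfy
\begin{equation}\label{eq:pure}
\|m\|\ge a,\qquad\|T\|\le\|m\|^K+\eta .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cover} there is a unit vector $w$ such that $C_1=\{x:\ip wx\ge a\}$ has measure at least $e^{-\rho N/2}$. Every measure on $C_1$ has $\|m\|\ge a$.

For a measure on spin configurations put $\chi=N^{-2}\sum_{i,j}\Cov(\sigma_i,\sigma_j)^2$. Revealing $\sigma_j$ lowers the expected variance of $\sigma_i$ by at least $\Cov(\sigma_i,\sigma_j)^2$. Revealing a uniformly chosen spin therefore lowers $N^{-1}\sum_i\Var\sigma_i\in[0,1]$ by at least $\chi$ on average. Start from $\mu(\cdot\mid C_1)$ and repeat this $\ell$ times. We find a set of fewer than $\ell$ sites such that, conditionally on their spins, the mean of $\chi$ is at most $1/\ell$. By Markov's inequality, some assignment to these spins has probability at least $2^{-\ell-1}$ and gives $\chi\le2/\ell$. Let $C$ be the part of $C_1$ with this assignment. For fixed $\ell$ and large $N$, $\mu(C)\ge e^{-\rho N}$.

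Let $R=\ip x{x'}$ be the overlap of two independent samples from $\mu(\cdot\mid C)$. Then $\E R=\|m\|^2$ and
\[
\Var R=N^{-2}\sum_{i,j}\big[(\E\sigma_i\sigma_j)^2-(\E\sigma_i\,\E\sigma_j)^2\big]\le2\sqrt\chi .
\]
Hence $\|T\|^2=\E R^K\le\|m\|^{2K}+K\sqrt{\Var R}$. This is at most $\|m\|^{2K}+\eta^2$ when $\ell=\ell(K,\eta)$ is large.
\end{proof}

\subsection{Response to a field}

We need a bound on the zero-temperature susceptibility that holds for fields of any shape. Using extra disorder to constrain the set of near ground states is an idea familiar from work on chaos \cite{Cha,Eld}. Here the field is absorbed by adding a few spins.

\begin{lemma}\label{lem:field}
Let $B=1+2\cdot3^{(K+1)/2}$. Uniformly in unit vectors $v\in\R^N$ and in $\lambda\in[0,1]$,
\[
\E\max_{x\in\Sigma_N}\big[e_J(x)+\lambda\ip vx\big]\le e_K+B\lambda^2+o(1).
\]
\end{lemma}

\begin{proof}
Write $\lambda\ip vx=N^{-1}\sum_ib_i\sigma_i$, so that $N^{-1}\sum_ib_i^2=\lambda^2$. The sites with $|b_i|>1$ contribute at most $\lambda^2$. Set those $b_i$ to zero, and put $\bar w=N^{-1}\sum_ib_i^2\le\lambda^2$.

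The law of $H$ is invariant under changing the sign of any spin, so we may give the $b_i$ independent random signs. By Jensen's inequality it then suffices to bound $N^{-1}\E\max X$, where
\[
X(\sigma)=-H(\sigma)+\sqrt{\pi/2}\,\sum_ib_iz_i\sigma_i
\]
and the $z_i$ are independent standard Gaussians. With $R=N^{-1}\sum_i\sigma_i\sigma_i'$ and $R_b=N^{-1}\sum_ib_i^2\sigma_i\sigma_i'$,
\begin{equation}\label{eq:incX}
\E\big(X(\sigma)-X(\sigma')\big)^2=2N(1-R^K)+\pi N(\bar w-R_b).
\end{equation}

Let $c_i=\sqrt{1+b_i^2}$ and $n_0=\lceil N\bar w\rceil\le N$. For a standard Gaussian tensor $J'$ on $\R^{N+n_0}$ define
\[
\phi(\sigma)=(c_1\sigma_1,\dots,c_N\sigma_N,1,\dots,1),\qquad Y(\sigma)=N^{-(K-1)/2}\ip{J'}{\phi(\sigma)^{\otimes K}}.
\]
Put $\alpha=\bar w+n_0/N$ and $\alpha'=R_b+n_0/N$, so that $0\le\alpha'\le\alpha$. Then
\[
\E\big(Y(\sigma)-Y(\sigma')\big)^2=2N\big[(1+\alpha)^K-(R+\alpha')^K\big].
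\]
We have $(1+\alpha)^K-(1+\alpha')^K\ge K(\bar w-R_b)$. Also $(1+u)^K-(R+u)^K$ is non-decreasing in $u\ge0$, because $|R+u|\le1+u$, and so $(1+\alpha')^K-(R+\alpha')^K\ge1-R^K$. Since $2K\ge\pi$, the increments of $Y$ dominate \eqref{eq:incX}. Hence $\E\max X\le\E\max Y$.

The terms of $Y$ with a repeated index have total variance $O(1)$, so they change the expected maximum by $O(\sqrt N)$. The remaining part is affine in each $c_i$ separately. By Jensen's inequality we may therefore replace the $c_i$ by independent variables in $\{1,\sqrt2\}$ with the same means, at a cost of $O(\sqrt N)$. The number $k$ of these that equal $\sqrt2$ satisfies
\[
\E k=\sum_i\frac{c_i-1}{\sqrt2-1}\le\tfrac54N\lambda^2 .
\]

A spin of weight $\sqrt2$ contributes to the covariance exactly as two equal spins of weight $1$. So, given the weights, $Y$ has the law of $-(N'/N)^{(K-1)/2}$ times the Hamiltonian \eqref{eq:H} on $N'=N+k+n_0$ spins, restricted to a subset of its configurations. By \eqref{eq:eK},
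\[
N^{-1}\E\max Y\le e_K\,\E(N'/N)^{(K+1)/2}+o(1).
\]
Finally, $z=N'/N-1$ lies in $[0,2]$ and has mean at most $\frac94\lambda^2+1/N$. On this interval $(1+z)^{(K+1)/2}\le1+\frac12 3^{(K+1)/2}z$ by convexity. As $\frac98e_K<2$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{Constants.} Since $K\ge3$, we can define $\delta\in(0,1)$ by $\delta^{1-2/K}=1/(64B)$. Then, for every $r\ge0$,
\begin{equation}\label{eq:key}
\min(\delta,r^K)\le\delta^{1-2/K}(r^K)^{2/K}=\frac{r^2}{64B}.
\end{equation}
Put $a=a(K,\delta)$ and $\Delta=a^2/(64B)$. Choose $\eta>0$ and $\rho\in(0,1/10)$ with
\begin{equation}\label{eq:small}
2\eta+\sqrt{8\rho}<\Delta,
\end{equation}
and take $\varepsilon\in(0,1)$ from Lemma~\ref{lem:pure}. Suppose that $Q+1\le\varepsilon N^K$ and that
\[
\PP\big(e_J(\hat x)\ge e_K-\Delta\big)>e^{-\rho N}.
\]
We derive a contradiction for large $N$. This proves the theorem with $c=\min(\Delta,\rho,\varepsilon/2)$.

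\emph{Stopping.} With $\tau$ as in \eqref{eq:tau}, there is a deterministic $t\le Q$ for which the event
\[
A_0=\{e_J(\hat x)\ge e_K-\Delta,\ \tau=t+1\}
\]
has probability at least $e^{-2\rho N}$. Let $\mu$ be the conditional law of $\hat x$ given $\F_t$ and $A_0$. The spaces $U_t$ and $U_{t+1}$ are both $\F_t$-measurable, so $\mu$ is supported on points satisfying
\begin{equation}\label{eq:support}
\|\Pi_tx^{\otimes K}\|<\delta\le\|\Pi_{t+1}x^{\otimes K}\|.
\end{equation}
Apply Lemma~\ref{lem:pure} with $U=U_{t+1}$. Take the first suitable $C$ in a fixed ordering of the subsets of $\Sigma_N$, so that $C$, $m$ and $T$ are $\F_t$-measurable. The event $A=A_0\cap\{\hat x\in C\}$ has probability at least $e^{-3\rho N}$.

\emph{Fixing a direction.} Conditionally on $A$, the probability that $\PP(A\mid\F_t)<e^{-4\rho N}$ is at most $e^{-4\rho N}/\PP(A)\le1/2$. Use a fixed $1$-net of the unit sphere of $\R^N$ and the pigeonhole principle. There are a deterministic unit vector $v$ and a deterministic $r\in\{0,1/N,\dots,1\}$ such that the $\F_t$-measurable event
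\[
G=\big\{\PP(A\mid\F_t)\ge e^{-4\rho N},\quad r\le\|m\|<r+1/N,\quad\ip vm\ge r/2\big\}
\]
has $\PP(G\mid A)\ge3^{-N}/(2N+2)$. In particular $\PP(A\cap G)\ge e^{-2N}$, and $r\ge a-1/N$ by \eqref{eq:pure}.

Write $\E'$ for expectation conditional on $A\cap G$. Since $G\in\F_t$, the conditional law of $\hat x$ given $\F_t$ is still $\mu(\cdot\mid C)$. Therefore
\begin{equation}\label{eq:corr}
\E'\ip v{\hat x}\ge r/2 .
\end{equation}

\emph{The gain.} Apply Lemma~\ref{lem:transport} to $A\cap G$. It gives a tensor $\tilde J$, standard Gaussian under $\E'$, with $J-\tilde J=D+D'$ and
\[
\E'\|D\|^2\le4N,\qquad\E'\|D'\|^2\le8\rho N .
\]
The tensor $D$ is $\F_t$-measurable and lies in $U_t$, so $\E'\ip D{\hat x^{\otimes K}}=\E'\ip D{\Pi_tT}$. By \eqref{eq:support}, \eqref{eq:pure} and \eqref{eq:key},
\[
\|\Pi_tT\|\le\min(\delta,r^K)+\eta+o(1)\le\frac{r^2}{64B}+\eta+o(1).
\]
Applying the Cauchy--Schwarz inequality to $D$ and to $D'$ gives
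\begin{equation}\label{eq:gain}
e_K-\Delta\le\E'e_J(\hat x)\le\E'e_{\tilde J}(\hat x)+\frac{r^2}{32B}+2\eta+\sqrt{8\rho}+o(1).
\end{equation}

\emph{The cost.} The vector $v$ is deterministic, so Lemma~\ref{lem:field} applies to $\tilde J$ under $\E'$. With $\lambda=r/(4B)$ and \eqref{eq:corr},
\begin{equation}\label{eq:cost}
\E'e_{\tilde J}(\hat x)\le e_K+B\lambda^2-\frac{\lambda r}2+o(1)=e_K-\frac{r^2}{16B}+o(1).
\end{equation}
Together, \eqref{eq:gain} and \eqref{eq:cost} give
\[
\Delta+2\eta+\sqrt{8\rho}\ge\frac{r^2}{32B}-o(1)\ge2\Delta-o(1),
\]
which contradicts \eqref{eq:small}. \qed

\subsection{Proof of Theorem~\ref{thm:large}}

We begin with two elementary observations. First, for a unit vector $w$ and $0\le q<1$,
\begin{equation}\label{eq:cap}
\#\{x\in\Sigma_N:\ip wx\ge q\}\le e^{Nh((1-q)/2)}.
\end{equation}
Indeed, for $\lambda\ge0$ the left side is at most $e^{-\lambda Nq}\prod_i2\cosh(\lambda\sqrt Nw_i)$. This is at most $(2e^{-\lambda q}\cosh\lambda)^N$, because $\ln\cosh\sqrt u$ is concave in $u$. Optimizing over $\lambda$ gives \eqref{eq:cap}.

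Second, let $V\subset\R^N$ be a subspace, and write $x\in\Sigma_N$ as $m+y$ with $m=\Pi_Vx$. Then $x^{\otimes K}=\sum_{S\subset\{1,\dots,K\}}x_S$, where $x_S$ has $y$ in the slots of $S$ and $m$ in the others. These tensors are orthogonal, and
\begin{equation}\label{eq:bin}
\sum_{|S|\le j}\|x_S\|^2=\PP\big(\Bin(K,\|y\|^2)\le j\big).
\end{equation}

The next lemma iterates Lemma~\ref{lem:cover} by an energy increment argument, as in weak regularity lemmas.

\begin{lemma}\label{lem:count}
Let $0\le j<K$ and $\delta,\theta_*\in(0,1)$, and suppose that $\PP(\Bin(K,u)\le j)<\delta^2/4$ for all $u\in(\theta_*,1]$. For every $\rho>0$ there is $\varepsilon>0$ such that, for large $N$ and every $U\subset(\R^N)^{\otimes K}$ with $\dim U\le\varepsilon N^{j+1}$,
\[
\#\{x\in\Sigma_N:\|\Pi_Ux^{\otimes K}\|\ge\delta\}\le e^{N(s(\theta_*)+\rho)}.
\]
\end{lemma}

\begin{proof}
Put $\delta'=2^{-K-1}\delta$, $a=\min_{d\le K}a(d,\delta')$ and $k=\lceil a^{-2}\rceil$. Say that $V$ \emph{explains} $x$ if $\|\Pi_Ux_S\|<\delta'$ whenever $|S|>j$.

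Let $\dim V\le k$ and $|S|>j$. Contract the tensors of $U$ with vectors of $V$ in the slots outside $S$, and let $U_{V,S}\subset(\R^N)^{\otimes|S|}$ be the span of the results. Its dimension is at most $k^K\varepsilon N^{|S|}$. If $\|\Pi_Ux_S\|\ge\delta'$, choose a unit tensor $u\in U$ with $\ip u{x_S}\ge\delta'$. Its contraction with the copies of $m$ lies in $U_{V,S}$ and has norm at most $1$, so $\|\Pi_{U_{V,S}}y^{\otimes|S|}\|\ge\delta'$.

For small $\varepsilon$, Lemma~\ref{lem:cover} thus provides at most $2^Ke^{\rho N/(4k)}$ unit vectors, depending only on $U$ and $V$, with the following property. If $V$ does not explain $x$, then one of them, $w$, has $\ip wy\ge a$. Adjoining $w$ to $V$ increases $\|\Pi_Vx\|^2$ by at least $a^2$.

Starting from $V=\{0\}$, every $x$ is therefore explained after at most $k$ steps. For large $N$, at most $e^{\rho N/2}$ subspaces can arise in this way. If $V$ explains $x$ and $\|\Pi_Ux^{\otimes K}\|\ge\delta$, then \eqref{eq:bin} gives
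\[
\delta\le\delta/2+\PP\big(\Bin(K,\|y\|^2)\le j\big)^{1/2}.
\]
Hence $\|y\|^2\le\theta_*$, that is, $\|\Pi_Vx\|\ge\sqrt{1-\theta_*}$. A $(1/N)$-net of the unit sphere of $V$ has polynomial size. By \eqref{eq:cap}, each $V$ therefore accounts for at most $e^{Ns(\theta_*)+o(N)}$ such points.
\end{proof}

\begin{proof}[Proof of (a)]
Put $\delta=\eta/4$ and $j=\lfloor\theta K\rfloor$. Choose $\theta_*\in(\theta,1)$ and $\rho>0$ with
\[
\sqrt{2(s(\theta_*)+2\rho)}\le\mathcal E(\theta)+\eta/2 .
\]
For large $K$ the hypothesis of Lemma~\ref{lem:count} holds, by Hoeffding's inequality. Also $Q+1=o(N^{j+1})$, so the lemma applies to $U_{t+1}$ for every $t\le Q$.

Fix $t\le Q$ and $x\in\Sigma_N$. We have $\ip{\Pi_tJ}{x^{\otimes K}}=\sum_{s\le t}g_s\ip{u_s}{x^{\otimes K}}$, a martingale with conditionally Gaussian increments and total conditional variance $\|\Pi_tx^{\otimes K}\|^2$. The exponential martingale inequality gives
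\begin{equation}\label{eq:before}
\PP\Big(\ip{\Pi_tJ}{x^{\otimes K}}\ge2\delta\sqrt N,\ \ \|\Pi_tx^{\otimes K}\|\le\delta\Big)\le e^{-2N}.
\end{equation}
Next, the set $S_t=\{x\in\Sigma_N:\|\Pi_{t+1}x^{\otimes K}\|\ge\delta\}$ is $\F_t$-measurable. Given $\F_t$, each $\ip{(I-\Pi_t)J}{x^{\otimes K}}$ is a centred Gaussian of variance at most $1$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:after}
\PP\Big(\max_{x\in S_t}\ip{(I-\Pi_t)J}{x^{\otimes K}}\ge\sqrt{2N(s(\theta_*)+2\rho)}\Big)\le e^{-\rho N}.
\end{equation}
Take a union bound over $x$ and $t$ in \eqref{eq:before}, and over $t$ in \eqref{eq:after}. Outside the exceptional event we may use both bounds at $x=\hat x$ and $t=\tau-1$. Their sum gives $e_J(\hat x)\le2\delta+\mathcal E(\theta)+\eta/2=\mathcal E(\theta)+\eta$.
\end{proof}

\begin{proof}[Proof of (b)]
Choose $\theta'\in(0,\theta)$ and $\zeta\in(0,1)$ such that $s'=s(\theta')-h(\zeta/2)$ is positive and $\sqrt{2s'}\ge\mathcal E(\theta)-\eta/4$. Let $v=N^{-1/2}(1,\dots,1)$. Let $\Gamma$ consist of the configurations with exactly $\lfloor N(1-\sqrt{1-\theta'})/2\rfloor$ negative spins. Then $|\Gamma|=e^{Ns(\theta')+o(N)}$, and $1-\ip vx^2\to\theta'$ on $\Gamma$.

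Put $j=\lfloor\theta K\rfloor-1$, and let $U$ be spanned by the product tensors having $v$ in all but at most $j$ slots. For large $N$, $\dim U\le2^KN^j\le N^{\theta K}$. The algorithm queries a basis of $U$ and outputs the $x\in\Gamma$ that maximizes $\ip{\Pi_UJ}{x^{\otimes K}}$.

Apply \eqref{eq:bin} with $V=\R v$, together with Hoeffding's inequality. For large $K$, and then large $N$, every $x\in\Gamma$ has $\|(I-\Pi_U)x^{\otimes K}\|\le\eta/16$. With probability at least $1-2e^{-N}$, the unqueried part of $J$ therefore changes every depth in $\Gamma$ by at most $\eta/8$. In that case
\[
e_J(\hat x)\ge\max_{x\in\Gamma}e_J(x)-\eta/4 .
\]

By \eqref{eq:cap}, a greedy selection finds $e^{Ns'-o(N)}$ points of $\Gamma$ with all mutual overlaps at most $1-\zeta$ in absolute value. For two such points, $\E(e_J(x)-e_J(x'))^2\ge2(1-(1-\zeta)^K)/N$. Comparison with independent Gaussians by Sudakov--Fernique gives
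\[
\E\max_{x\in\Gamma}e_J(x)\ge\sqrt{1-(1-\zeta)^K}\,\sqrt{2s'}-o(1).
\]
For large $K$ and $N$ this exceeds $\mathcal E(\theta)-\eta/2$. Gaussian concentration completes the proof.
\end{proof}

\section{Conclusion}

For $K\ge3$ the ruggedness of the $K$-spin landscape defeats every search that measures less than a constant fraction of it, whether or not the search is local or stable. For large $K$ the depth that can be reached is an explicit function of the query exponent. The SK model behaves differently, and the proof shows where the difference enters: the depth $r^K$ gained near the origin is negligible against the susceptibility cost $r^2$ only when $K>2$.

The results have limits. The constant $c(K)$ is very small, and the exact depth attainable at fixed $K$ with a given number of queries is not determined here. The couplings must be Gaussian in our proofs; for discrete couplings, one exact query with suitable real coefficients would reveal all of them. Nor do the theorems restrict an algorithm that reads the whole tensor. Whether such an algorithm can approach the ground state in polynomial time remains open.

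\end{document}
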